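\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ep}{\epsilon}
\newcommand{\bd}{\partial}
\newcommand{\CC}{\mathcal C}

\begin{document}

\title{Schedules and short curves of Weil--Petersson geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a bounded factor, how short a curve becomes along an arbitrary Weil--Petersson geodesic. The answer depends on twisting and on the times at which the geometry next to the curve changes. For products of large powers of partial pseudo-Anosov maps these times solve an explicit convex scheduling problem. For generic exponents we obtain the complete list of short curves, with decay exponents $2$ and $1-3^{-j}$. It follows that subsurface coefficients, even when known up to a bounded additive error, do not determine the short curves, and that the characterization conjectured by Minsky and Modami fails.
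\end{abstract}
\maketitle

\section{Introduction}

The \emph{itinerary} of a Weil--Petersson (WP) geodesic in $\Teich(S)$ records which curves become short along it, when, and how short. In a hyperbolic $3$--manifold $S\times\mathbb R$ the short curves can be read from the subsurface coefficients $d_Y$ of the end invariants \cite{Mi}. Brock, Masur and Minsky conjectured that a WP geodesic with the same ending laminations has the same short curves \cite[Conjecture 1.8]{BMM1}. Minsky and Modami \cite{MMo} found additional ones: the boundary of a subsurface $Z$ can become short \emph{indirectly}, when $Z$ is filled by smaller subsurfaces with large coefficients. They proposed that this always happens, and that it is the only new source of short curves \cite[Conjecture 5.4]{MMo}.

We show that the missing information is \emph{timing}. We give a formula for the minimal length of a curve along any WP geodesic. We compute the timing, and with it the short curves, for products of large powers of partial pseudo-Anosov maps. Finally we deduce that there is no criterion in terms of subsurface coefficients.

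\subsection*{The length of a short curve}
Fix a small constant $\ep_0=\ep_0(S)$. Let $g$ be a WP geodesic from $p$ to $q$, and let $\alpha$ be a curve of length at least $\ep_0$ at $p$ and $q$. Suppose that the interval
\[I=\{t:\ell_\alpha(g(t))\le\ep_0\}\]
is not empty. On each side of $\alpha$, consider the shortest orthogeodesic that leaves $\alpha$ on that side and returns to $\alpha$. It is replaced by another arc at finitely many times $t_j\in I$, and at such a time the derivative of its length drops by some $\eta_j\ge0$. Let $w$ be the positive piecewise linear function on $I$ which equals $1$ at both ends and whose slope increases by $\eta_j\,w(t_j)^3$ at $t_j$.

\begin{thm}\label{thm:length}
With multiplicative constants depending only on $S$,
\[
\frac1{\min_g\ell_\alpha}\ \asymp\ d_\alpha(p,q)+\frac1{\min_I w^2}.
\]
In particular, $\alpha$ becomes very short if and only if one of the numbers $d_\alpha(p,q)$ and $\sum_j\eta_j\dist(t_j,\bd I)$ is very large.
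\end{thm}

The changes of arc play the role of the blocks adjacent to a Margulis tube in the model of \cite{Mi}. In the $3$--manifold only their number matters. Along a WP geodesic a single change can make $\alpha$ arbitrarily short, provided it is fast and far from the ends of $I$.

\subsection*{Schedules}
Let $\psi_1,\dots,\psi_m$ be partial pseudo-Anosov maps with connected proper supports $X_1,\dots,X_m$, any two of which are disjoint or overlap. Let $\prec$ be the partial order generated by the pairs $i<j$ for which $X_i$ and $X_j$ overlap. Let $L_i$ be the WP translation length of $\psi_i$ on $\Teich(X_i)$. Fix weights $a_i>0$ and a point $x$ on which all curves are longer than $\ep_0$, and set
\[
k_i=\lfloor na_i/L_i\rfloor,\qquad q_n=\psi_1^{k_1}\cdots\psi_m^{k_m}x,\qquad Y_i=\psi_1^{k_1}\cdots\psi_{i-1}^{k_{i-1}}X_i .
\]
A \emph{schedule} is a choice of intervals $[s_i,e_i]\subset[0,1]$ with $e_i\le s_j$ whenever $i\prec j$. Its \emph{energy} is $\sum_i a_i^2/(e_i-s_i)$. There is a unique schedule of least energy $E_0$. A \emph{transition} is a time $T\in(0,1)$ at which some of its intervals end and others start. Let $Z_T$ be the subsurface filled by the corresponding $Y_i$. The \emph{generic} weights, defined in \S\ref{ss:program}, include all weights outside a set of codimension one.

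\begin{thm}\label{thm:schedule}
For generic weights and large $n$, the geodesic $g_n$ from $x$ to $q_n$ has length $n\sqrt{E_0}+O(1)$, and every curve $\alpha$ satisfies the following.
\begin{enumerate}
\item If $\alpha$ is a boundary curve of some $Y_i$, then $\min_{g_n}\ell_\alpha\asymp n^{-2}$.
\item Otherwise, let $N\ge0$ be the number of transitions $T$ with $\alpha\subset\bd Z_T$. Then
\[\min\{1,\min_{g_n}\ell_\alpha\}\ \asymp\ n^{-(1-3^{-\lceil N/2\rceil})}.\]
\end{enumerate}
The constants do not depend on $n$ or $\alpha$.
\end{thm}

Thus $\alpha$ does not become short if $N=0$, and the indirect exponents are $\frac23,\frac89,\frac{26}{27},\dots$. In the quasi-Fuchsian manifold determined by $x$ and $q_n$, only the curves $\bd Y_i$ become short \cite{Mi}. So for these families the mismatch discovered in \cite{MMo} consists exactly of the remaining boundary curves of the $Z_T$.

\subsection*{Itinerary and subsurface coefficients}
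The optimal schedule depends on WP translation lengths, and these are not seen by curve complexes. This gives a negative answer to the problem of describing the itinerary by subsurface coefficients.

\begin{thm}\label{thm:nogo}
Let $S$ be the sphere with $14$ punctures. There are a curve $\alpha$, constants $D,\ep>0$, and pairs $(p_n,q_n)$ and $(p'_n,q'_n)$ in a fixed thick part of $\Teich(S)$, such that
\[|d_Y(p_n,q_n)-d_Y(p'_n,q'_n)|\le D\]
for every subsurface $Y$, annuli included, whereas
\[\min_{\overline{p_nq_n}}\ell_\alpha\ge\ep\qquad\text{and}\qquad\min_{\overline{p'_nq'_n}}\ell_\alpha\asymp n^{-2/3}.\]
Moreover $\alpha$ is the boundary of a subsurface filled by two subsurfaces whose coefficients tend to infinity. Hence part (1) of \cite[Conjecture 5.4]{MMo} is false.
\end{thm}

For general endpoints, Theorem \ref{thm:length} takes $I$, $t_j$ and $\eta_j$ as input. We pass from the endpoints to the timing only in the setting of Theorem \ref{thm:schedule}.

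\subsection*{Brief historical sketch}
Rafi \cite{R} related the short curves of a Teichm\"uller geodesic to subsurface coefficients. For WP geodesics, the case of bounded combinatorics is in \cite{BMM2}, and Modami \cite{Mo} controlled lengths for narrow end invariants. Non-annular bounded combinatorics and the first indirect examples are in \cite{MMo}, which also reports that the analogous filling criterion fails for Teichm\"uller geodesics.

Our analysis starts from Wolf's Hessian formula \cite{Wf}. The collar equations of Proposition \ref{prop:collar} refine expansions of Wolpert \cite{Wo}. His error terms involve the full WP speed, and ours involve only the speed next to the collar. This is what allows us to treat long geodesics that move quickly elsewhere. Horizontal paths of metrics and their geodesic equation are discussed in \cite{T,Y,RT}. The scheduling problem is a form of the geodesic problem in CAT(0) cube complexes \cite{OP,AOS}.

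\subsection*{Plan of the paper}
Section \ref{sec:background} collects background. Section \ref{sec:local} studies the geometry next to a short curve. Section \ref{sec:bgi} proves an auxiliary bound on subsurface projections away from the times when the boundary is short. Sections \ref{sec:length}, \ref{sec:schedule} and \ref{sec:nogo} prove the three theorems.

\section{Background}\label{sec:background}

Let $S$ be a connected orientable hyperbolic surface of finite type. A \emph{curve} is essential and simple, while a \emph{closed curve} need not be simple. A curve is \emph{short} if its length is at most $\ep_0$. Constants $c,C$ depend only on $S$ unless stated otherwise. The \emph{collar} of a curve is its standard collar.

\subsection{Subsurface projections}
We use $\pi_Y$ and $d_Y$ as in \cite{MM2}. For non-annular $Y$, the set $\pi_Y(X)$ is the projection of a Bers pants decomposition of $X$. For the annulus about $\alpha$, the set $\pi_\alpha(X)$ consists of the arcs orthogonal to $\alpha$. So if a lift of $\beta$ crosses a lift of $\alpha$, its orthogonal projection to the latter has length $\ell_\alpha\,(d_\alpha(X,\beta)+O(1))$. A multicurve \emph{cuts} $Y$ if its projection to $Y$ is not empty.

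\begin{enumerate}
\item[(C1)] For large $A$, the WP distance $d(X,X')$ is comparable, up to additive and multiplicative constants, to the sum of the non-annular coefficients $d_Y(X,X')$ that exceed $A$ \cite{Br,MM2}.
\item[(C2)] Curve complexes are hyperbolic \cite{MM1}. A geodesic in $\CC(S)$ whose vertices all cut $Y\subsetneq S$ has bounded projection to $\CC(Y)$ \cite{MM2}.
\item[(C3)] If $Y$ and $Y'$ overlap, then $\min\{d_Y(X,\bd Y'),d_{Y'}(X,\bd Y)\}\le C$ \cite{Be}.
\item[(C4)] Let $\psi$ be a partial pseudo-Anosov map with support $W$. Then $k\mapsto\pi_W(\psi^kX)$ is a quasi-geodesic \cite{MM1}. The coefficients $d_Y(X,\psi^kX)$ are bounded independently of $k$ and $Y$, provided $Y$ is neither $W$ nor an annulus about a curve of $\bd W$ \cite[Lemma 7.4]{Mo}.
\end{enumerate}

\subsection{Weil--Petersson geometry}
The WP completion is CAT(0). The closure of the stratum of a multicurve is convex, and is the product of the completed Teichm\"uller spaces of the complementary pieces. Pseudo-Anosov maps have axes \cite{DW}. Lengths of closed curves are convex \cite{Wf,Wo}. We also need the following.

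\begin{enumerate}
\item[(W1)] If $\beta$ is a curve with $\ell_\beta\le L$, then $\|\grad\sqrt{\ell_\beta}\|\asymp1$, with constants depending on $L$. Length gradients of disjoint curves have positive inner product. The distance to the stratum of a multicurve $\beta$ is at most $\sqrt{2\pi\ell_\beta}$ \cite{Wo}. In particular, any power of the Dehn twist about a curve $\beta$ moves a point by at most $C\sqrt{\ell_\beta}$.
\item[(W2)] For a closed geodesic $\gamma$ we have $\|\grad\ell_\gamma\|\le C\int_\gamma\min\{1,\inj\}^{-1/2}$. This is the mean value inequality for quadratic differentials.
\item[(W3)] If $\ell_\alpha\ge\ep$ along a geodesic of length at most $L$, then the coefficient $d_\alpha$ of its endpoints is bounded in terms of $\ep$ and $L$ \cite[Corollary 4.10]{Mo}.
\end{enumerate}

\section{The geometry next to a short curve}\label{sec:local}

\subsection{Horizontal lifts}
Lift a WP geodesic $g$ to a path of hyperbolic metrics $m_t$ on $S$ with velocity $h=2\re\Phi_t$, where $\Phi_t$ is an integrable holomorphic quadratic differential \cite{T}. Put
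\[\mu=|\Phi|/m,\qquad f=2(2-\Delta)^{-1}\mu^2 .\]
The logarithm of the length of a tangent vector changes at rate at most $\mu$, and $\int f\,dA=\int\mu^2dA$ is the squared speed. If $S$ has punctures, the tensors below are bounded and the area is finite, so the computations are unchanged.

Wolf \cite[Theorem 1.1, Lemma 5.1]{Wf} proved that $\mu^2\le3f$, and that for a closed geodesic $\gamma$ with unit tangent $e$,
\begin{equation}\label{eq:wolf}
\ell_\gamma''=\int_\gamma f+\int_\gamma(U_s^2+U^2),\qquad\text{where } U-U_{ss}=\im\Phi(e,e).
\end{equation}
The second integral is at most $\int_\gamma\mu^2$. Hence
\begin{equation}\label{eq:hess}
\int_\gamma f\le\ell_\gamma''\le4\int_\gamma f,\qquad|\ell_\gamma'|\le\int_\gamma\mu .
\end{equation}

\begin{lem}\label{lem:harnack}
We have $f(p)\le Ce^{Cd(p,q)}f(q)$ and $|\bd_t\mu|\le Cf$.
\end{lem}

\begin{proof}
Since $|\Delta f|\le4f$, the first claim is Harnack's inequality in the universal cover.

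Let $k=\bd_th$. Differentiate $\tr h=0$ and $\dv h=0$, and use that $\nabla h$ is totally symmetric. This gives $\tr k=|h|^2=8\mu^2$ and $\dv k=\frac34\nabla|h|^2$. So the trace-free part $k^\circ$ has divergence $2\nabla\mu^2$. The tensor $-2\Hess^\circ f$ has the same divergence, because $\dv\Hess^\circ u=\frac12\nabla(\Delta u-2u)$. Both tensors are $L^2$--orthogonal to the real parts of holomorphic quadratic differentials; for $k^\circ$ this is the geodesic equation. Therefore they are equal, and $\bd_t|h|^2=-4\langle h,\Hess f\rangle$. Finally $|\Hess f|\le Cf$, by the first claim, Cauchy estimates for $\Phi$, and Schauder estimates.
\end{proof}

The next lemma converts such inequalities into bounds that do not depend on the duration of the time interval.

\begin{lem}\label{lem:calculus}
Let $\phi$ have oscillation $D$ on an interval, and let $v\ge0$ satisfy $v^2\le\phi''$ and $|v'|\le\phi''$. Then $\int v\le C(\sqrt D+D)$.
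\end{lem}

\begin{proof}
Cutting at the minimum of $\phi$ and reversing time, we may assume that $\phi$ increases on $[a,b]$. Put $v_0=v(a)$ and $u=\phi'-\phi'(a)$, so that $|v-v_0|\le u\le\phi'$. Where $u\ge v_0/2$ we have $v\le3\phi'$, and this contributes at most $3D$. On the remaining initial interval, of length $l$, we have $v_0/2\le v\le3v_0/2$. There $\phi''\ge v_0^2/4$, so $v_0^2l^2\le8D$.
\end{proof}

\begin{lem}\label{lem:crossing}
Suppose a curve $\beta$ has length at most $L$ on a geodesic segment, and a closed curve $\gamma$ has $i(\beta,\gamma)=n\ge1$. If $\ell_\gamma$ has oscillation $D$ on the segment, then $\log\ell_\beta$ has oscillation at most $C_L(\sqrt{D/n}+D/n)$.
\end{lem}

\begin{proof}
By \eqref{eq:hess}, the function $v=|(\log\ell_\beta)'|$ satisfies $v^2,|v'|\le4\max_\beta f$. Since $\gamma$ crosses the collar of $\beta$ at least $n$ times, Lemma \ref{lem:harnack} gives $\ell_\gamma''\ge c_Ln\max_\beta f$. Apply Lemma \ref{lem:calculus}.
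\end{proof}

\subsection{The collar equations}
Let $\alpha$ be short, and write $\ell=\ell_\alpha$ and $r=\sqrt\ell$. Let
\[F(t)=\text{the maximum of $f$ on the boundary of the collar of }\alpha .\]
The injectivity radius there is bounded below, so $F\le C$ when $g$ has unit speed.

In the annular cover use the coordinate $z=\theta+iy$, with $\theta\in\mathbb R/\mathbb Z$ and $|y|<\pi/2\ell$. Then $m=(\ell\cosh\rho)^2|dz|^2$, where $\rho$ is the signed distance to $\alpha$ and $\cosh\rho=1/\cos\ell y$. Write $\Phi=(\varphi_0+\varphi_*)dz^2$, where $\varphi_0$ is constant and $\varphi_*$ has mean zero on circles. Let $s$ be the flat distance to the boundary of the collar, and suppose $\mu\le v$ on that boundary. Then inside the collar
\begin{equation}\label{eq:modes}
m^{-1}\le C(1+s)^2,\qquad|\varphi_0|\le Cv,\qquad|\varphi_*|\le Cve^{-2\pi s}.
\end{equation}
We have $\ell'=\re\varphi_0/\ell$. Put
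\[J=\im\varphi_0/\ell,\qquad\sigma=J/2r,\qquad\zeta=r'+i\sigma .\]

\begin{prop}\label{prop:collar}
There is a function $H\ge0$ with $F\asymp H/\ell^2+\ell'^2+J^2$ such that
\begin{equation}\label{eq:lJ}
\ell''=\frac{\ell'^2+3J^2}{2\ell}+H,\qquad J'=-\frac{\ell'J}{\ell}+O(H).
\end{equation}
Consequently $\ell''\ge c\ell^2F$, and
\begin{equation}\label{eq:collar}
r''\ge\frac{3\sigma^2}r,\quad(r+r^7)''\ge cr^3F,\quad(r^3\sigma)'=O(r^6F),\quad|\zeta|'=O(r^3F).
\end{equation}
\end{prop}

\begin{proof}
In the cover, $\int_\alpha f=\int\mu^2G\,dA$, where $G\asymp e^{-2|\rho|}$ depends only on $\rho$. So both terms of \eqref{eq:wolf} are diagonal in the Fourier modes. For $\Phi=\varphi_0dz^2$ one checks that $f=|\varphi_0|^2/(2\ell^4\cosh^2\rho)$ and that $U$ is constant. This gives the first formula in \eqref{eq:lJ}, where $H$ is a non-negative quadratic form in $\varphi_*$. By the mean value inequality along $\alpha$,
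\[H\asymp\int\mu_*^2e^{-2|\rho|}dA,\qquad\mu_*=|\varphi_*|/m .\]
The function $J$ is $d\ell$ evaluated on the field obtained by replacing $\Phi$ with $-i\Phi$. This field is parallel because the metric is K\"ahler. So polarization gives the second formula.

By Lemma \ref{lem:harnack}, $F$ is comparable to the sum of the means of $f$ on the two boundary circles. This sum is $\int\mu^2G_1\,dA$, where $G_1$ depends only on $\rho$, is bounded in the collar, and is comparable to $\ell^{-2}e^{-2|\rho|}$ outside it. The mode $\varphi_0$ contributes $\asymp\ell'^2+J^2$. The other modes contribute at most $CH/\ell^2$. Conversely, the part of $H$ outside the collar is at most $C\ell^2F$ by the form of $G_1$. The same holds for the part inside, by \eqref{eq:modes} with $v^2=3F$. This proves the estimate for $F$.

In terms of $r$ and $\sigma$, equations \eqref{eq:lJ} read
\[r''=\frac{3\sigma^2}r+\frac H{2r},\qquad\sigma'=-\frac{3\sigma r'}r+O\Big(\frac Hr\Big),\]
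and $r^3F\asymp H/r+r^5|\zeta|^2$. These imply \eqref{eq:collar}.
\end{proof}

\subsection{Calm intervals}
By an area bound, on each side of $\alpha$ there is an embedded orthogeodesic $\kappa$ from $\alpha$ to $\alpha$ whose part outside the collar has length at most $R_0=R_0(S)$. We choose $\ep_0$ so small that collars of short curves are much wider than $R_0$. Then no such arc crosses another short curve. The arc determines a pair of pants $Q$ adjacent to $\alpha$ on the given side, with boundary of bounded length. A non-annular subsurface that is not cut by $\bd Q$ is disjoint from $Q$.

Call an interval on which $\alpha$ is short \emph{calm} if some $\phi$ with $\phi''=F$ has oscillation at most $\eta_0$ on it. Here $\eta_0=\eta_0(S)$ is a small constant.

\begin{lem}\label{lem:calm}
Let $[a,b]$ be calm.
\begin{enumerate}
\item[(a)] On each side of $\alpha$ there is an adjacent pair of pants $Q$ whose boundary has bounded length throughout. So $d_Y(g(a),g(b))\le C$ for every non-annular $Y$ cut by $\bd Q$.
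\item[(b)] With a suitable sign convention, the twisting of $g(b)$ relative to $g(a)$ about $\alpha$ is $\pi\int_a^bJ\ell^{-2}\,dt+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E\subset S$ be the $10(R_0+1)$--neighborhood of the boundary of the collar at time $a$, and let $v(t)=\max_E\mu$. As long as $\int_a^tv\le1/10$, lengths in $E$ change by a factor less than $2$. The shortest loop homotopic to $\alpha$ through a point of the original boundary then has length $\asymp1$. So $E$ stays within bounded distance of the boundary of the current collar, and $v^2,|v'|\le CF$. By Lemma \ref{lem:calculus}, $\int_a^tv\le C\sqrt{\eta_0}<1/10$. By continuity this holds up to time $b$, which proves (a).

For (b), regard the collar at time $a$ as a fixed annulus $N$. Let $z_t$ map $(N,m_t)$ conformally onto a flat cylinder of circumference $1$. The boundary of $N$ stays near that of the current collar. Hence \eqref{eq:modes} holds on $N$, and $dz_t=(1+O(e^{-2\pi s}))\,dz$ away from the two ends.

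Let $\tau(t)$ be the increase of $\re z_t$ along a fixed arc crossing $N$. At each end the arc extends, by a path of bounded length in $E$, to the collar of another lift of $\alpha$. So $\tau(b)-\tau(a)$ is the relative twisting up to bounded error.

The derivative $V$ of $z_t$ satisfies $\bar\bd V=\overline\Phi/m$, and $\im V$ is constant on each boundary circle. Averaging over circles shows that the mean of $\re V$ changes from one boundary circle to the other by $2\im\iint\overline\Phi/m$. The non-constant part of $V$ is obtained by integrating $\overline\Phi/m$ against an integrable kernel that decays exponentially along the cylinder. By \eqref{eq:modes} it is therefore $O(v)$ on $\bd N$. Using \eqref{eq:modes} again,
\[\iint\overline\Phi/m=\overline{\varphi_0}\int\frac{\cos^2\ell y}{\ell^2}\,dy+O(v)=\frac{\pi\overline{\varphi_0}}{2\ell^3}+O(v).\]
Thus $\tau'=-\pi J/\ell^2+O(v)$, and we have seen that $\int v\le1$.
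\end{proof}

\begin{cor}\label{cor:twist}
If $\delta\le\ell_\alpha\le\ep_0$ on $[a,b]$, then $d_\alpha(g(a),g(b))\le C/\delta$. If also $\ell_\alpha$ has oscillation at most $c\delta^2$, then $[a,b]$ is calm.
\end{cor}

\begin{proof}
The second claim follows from $\ell''\ge c\ell^2F$. So an interval on which $\ell$ is monotone and $\delta'\le\ell\le2\delta'$ is a union of at most $C/\delta'$ calm intervals. On it $J^2\le\ell\ell''$ and $|J'|\le C\ell''$ by \eqref{eq:lJ}. Lemma \ref{lem:calculus}, with $v=|J|/\delta'$, gives $\int|J|\le C\delta'$. By Lemma \ref{lem:calm} the twisting over this interval is at most $C/\delta'$. Now sum over dyadic $\delta'\ge\delta$.
\end{proof}

\section{Projections while a curve is not short}\label{sec:bgi}

This section proves the tool that relates the interval $I$ to the endpoints.

\begin{thm}\label{thm:bgi}
Suppose $\ell_\alpha\ge\ep_0$ on the geodesic $\overline{pq}$. Then $d_Y(p,q)\le C$ if $Y$ is the annulus about $\alpha$, or is non-annular with $\alpha\subset\bd Y$.
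\end{thm}

We treat separately the times when the geodesic is far from the stratum of $\alpha$ and the times when it is near.

\subsection{Strips}
A \emph{strip} is a pair of lifts $A_1,A_2$ of $\alpha$ that are separated by exactly one other lift $A$. For $X\in\Teich(S)$, the \emph{overlap} is the segment of $A_1$ within distance $1$ of $A_2$. Let $\lambda(X)$ be its length, or $0$ if it is empty. Let $n_\beta$ be the number of lifts of a curve $\beta$ that \emph{cross the strip}, that is, cross both $A_1$ and $A_2$. This number does not depend on $X$.

Such a lift $B$ meets $A_1$ and $A_2$ within $2\ell_\beta$ of each other, since otherwise two translates of $A_1$ along $B$ would separate them. So if $\ell_\beta\le L$, these crossing points lie in an interval of $A_1$ of length $\lambda+C_L$. Together with the collar lemma, this gives
\begin{equation}\label{eq:strip}
n_\beta\le C_L(\lambda+1),\qquad\ell_{bb'}\le2\lambda+C_L .
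\end{equation}
Here $b,b'\in\pi_1(S)$ generate the stabilizers of two lifts that cross the strip, of curves of length at most $L$.

\begin{prop}\label{prop:strip}
For all sufficiently small $R$ the following holds. Suppose the overlap of a strip is empty at both ends of a geodesic segment $g$. Then every point of $g$ is within distance $R$ of a point $Z$ with $\lambda(Z)\le1/R$.
\end{prop}

The idea is to replace the overlap by a closed curve, whose length is convex. We allow a perturbation of size $R$ because one passage through a very thin collar need not behave convexly.

\begin{proof}
Otherwise there is a sequence of examples with $R\to0$ and
\[N:=\sup_t\ \inf_{d(Z,g(t))<R}\lambda(Z)\ \ge\ 1/R .\]
We suppress the index and pass to subsequences freely. Choose $X=g(t_*)$ at which the infimum is at least $N-1$.

\smallskip\emph{Step 1: Spirals.}
Let $\beta$ satisfy $n_\beta\ge1$ and $\ell_\beta(X)\le\ep_0/2$, and let $\tau=d_\beta(X,\alpha)$. We claim that
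\begin{equation}\label{eq:spiral}
n_\beta\,\tau\,\ell_\beta(X)\le C\big(n_\beta+N\ell_\beta(X)\big).
\end{equation}
We may assume that $\tau\ell_\beta(X)$ exceeds a large constant. Follow $g$ from $X$ in a direction in which $\ell_\beta$ does not decrease. Stop at a point $X'$ which is an endpoint of $g$ or has $\ell_\beta=\ep_0/2$. By Corollary \ref{cor:twist}, $d_\beta(X',\alpha)\ge\tau/2$. So at $X'$ the lines $A_1$ and $A_2$ run together along each of the $n_\beta$ lifts, for a length at least $\tau\ell_\beta(X')/2-C$.

In particular $X'$ is not an endpoint, so $\ell_\beta(X')=\ep_0/2$. On the $R$--ball about $X'$ we then have $\ep_0/4\le\ell_\beta\le\ep_0$, and the twisting changes by a bounded amount. Hence $\lambda\ge cn_\beta\tau$ on this ball. So $N\ge cn_\beta\tau$, which proves \eqref{eq:spiral}.

\smallskip\emph{Step 2: Opening the thinnest collars.}
Let $\varrho=R/C_1$ with $C_1$ large. For each curve with $\ell_\beta<\varrho^2$ in turn, flow along $\grad\sqrt{\ell_\beta}$ until $\ell_\beta=\varrho^2$. By (W1) this moves $X$ by $O(\varrho)$, to a point with systole at least $\varrho^2$.

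If a short curve has $\sqrt{\ell_\beta(X)}$ larger than a suitable multiple of $\varrho$, then its length changes by a bounded factor along the geodesic between these two points. Its twisting changes by $O(1/\ell_\beta)$, by Corollary \ref{cor:twist}. About each of the other short curves, apply Dehn twists to make the twisting of $\alpha$ bounded. This moves the point by a further $O(\varrho)$.

We obtain $\hat X$ with $d(X,\hat X)<R$ and systole at least $cR^2$. Put $M=\lambda(\hat X)\ge N-1$. In Steps 2 and 3 all lengths are measured at $\hat X$. For curves with $\ell_\beta\to0$, the number $s_\beta=\ell_\beta\,d_\beta(\hat X,\alpha)$ satisfies, by \eqref{eq:spiral},
\begin{equation}\label{eq:spiral2}
n_\beta s_\beta\le Cn_\beta+o(M).
\end{equation}

\emph{Step 3: A closed curve that follows the overlap.}
Assume that $\hat X$ converges in the compactified moduli space, and that $\alpha$ converges on compact sets to a geodesic lamination. Choose a pants decomposition $P$ which contains the curves whose lengths tend to $0$, and whose other curves converge to closed geodesics that are not leaves of this lamination. Its lengths are bounded by some $L\ge1$, and $\alpha$ crosses those other curves at angles bounded below. Set $s_\beta=0$ for them. From now on constants may depend on the sequence.

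A lift of $\alpha$ that enters the collar of a lift of $\beta\in P$ must cross it, since $\alpha$ is simple. Outside the collars, arcs of $\alpha$ have bounded length. So the overlap consists, up to bounded errors, of arcs of bounded length and one collar crossing for each lift of $P$ that crosses the strip. A crossing of the collar of $\beta$ has length comparable to $\omega_\beta+s_\beta$, where
\[\omega_\beta=1+\log^+(1/\ell_\beta)\le C\log(1/R)=o(M).\]
By \eqref{eq:spiral2}, each single crossing has length $o(M)$, and $M\asymp\sum_{\beta\in P}n_\beta\omega_\beta$.

Call $\beta$ \emph{heavy} if $n_\beta\omega_\beta/M$ has a positive limit. Heavy curves exist, and they satisfy $n_\beta\to\infty$. Let $B$ and $B'$ be the first and last lifts of heavy curves that cross the strip. Let $b,b'$ generate their stabilizers, and let $\gamma=bb'$. The segment of $A_1$ between the collars of $B$ and $B'$ has length $M-o(M)$. The axis of $\gamma$ stays within bounded distance of a uniform quasi-geodesic, made of translates of this segment joined by arcs of bounded length on collar boundaries. So
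\[\ell_\gamma(\hat X)=2M-o(M).\]
The action on the tree dual to $P$ shows that $i(\beta,\gamma)\ge2n_\beta-4$ for heavy $\beta$. By (W2),
\[R\,\|\grad\ell_\gamma(\hat X)\|\le CRM+C\sum_{\beta\in P}n_\beta(1+s_\beta)\,R/\sqrt{\ell_\beta}.\]
Each term is $o(M)$. Indeed, if $R/\sqrt{\ell_\beta}\to0$, use $n_\beta(1+s_\beta)=O(M)$. Otherwise $\ell_\beta\asymp R^2$, so $\omega_\beta\to\infty$, and $n_\beta(1+s_\beta)=o(M)$ by \eqref{eq:spiral2}. Convexity of $\ell_\gamma$ now gives
\begin{equation}\label{eq:ball}
\ell_\gamma\ge2M-o(M)\quad\text{within distance $2R$ of }\hat X .
\end{equation}

\emph{Step 4: Convexity.}
Let $[t_-,t_+]\ni t_*$ be the largest interval on which $\ell_b,\ell_{b'}\le4L$ along $g$. Choose $Z_\pm$ within $R$ of $g(t_\pm)$ with $\lambda(Z_\pm)\le N+1$. Let $Z(t)$, for $t\in[t_-,t_+]$, be the geodesic joining them. It stays within $R$ of $g(t)$, and $\ell_b,\ell_{b'}\le5L$ along it.

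By \eqref{eq:strip}, $\ell_\gamma(Z_\pm)\le2M+O(1)$. By \eqref{eq:ball}, $\ell_\gamma(Z(t_*))\ge2M-o(M)$. On one side of $t_*$, say $[t_*,t_+]$, the convex function $\ell_\gamma(Z(t))$ does not decrease as we move away from $t_*$. So its oscillation there is $o(M)$. By Lemma \ref{lem:crossing}, $\log\ell_\beta$ changes there by $o(\omega_\beta)$ for every heavy $\beta$.

If $\omega_\beta$ is bounded, this gives $\ell_\beta(Z_+)\le L+o(1)$. Otherwise $\ell_\beta(Z(t_*))\le C\ell_\beta(\hat X)$, by (W1) and the systole bound, and so $\ell_\beta(Z_+)\to0$. In both cases $\ell_\beta(g(t_+))<4L$. Hence $t_+$ is an endpoint of $g$, where $\lambda=0$. This contradicts \eqref{eq:strip}, because $n_\beta\to\infty$.
\end{proof}

\subsection{Near the stratum}
For $\ep\le\ep_0$, let $u_\ep$ be the distance to the convex set $\{\ell_\alpha\le\ep\}$. It is a convex function.

\begin{lem}\label{lem:near}
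Given $\ep\le\ep_0$ and $U$, there are $\eta,D>0$ with the following property. Suppose that on $g([a,b])$ we have $\ell_\alpha\ge\ep$ and $u_\ep\le U$, and that $u_\ep$ has oscillation at most $\eta$. Then $d_\alpha(g(a),g(b))\le D$. Moreover, on each side of $\alpha$ there is an adjacent pair of pants $Q$ such that $d_Y(g(a),g(b))\le D$ for all non-annular $Y$ cut by $\bd Q$.
\end{lem}

\begin{proof}
Choose $Z(a),Z(b)\in\{\ell_\alpha\le\ep\}$ that realize $u_\ep(g(a))$ and $u_\ep(g(b))$ up to $\eta$. Join them by a geodesic $Z(t)$, which lies in this set. The segment from $g(t)$ to $Z(t)$ has length at most $u_\ep(g(t))+2\eta$. So $\ell_\alpha<\ep$ only on a final piece of length at most $2\eta$. Hence $\ell_\alpha\ge\ep-C\eta$ on all these segments, and in particular along $Z$.

For small $\eta$, the geodesic $Z$ is calm by Corollary \ref{cor:twist}. That corollary and Lemma \ref{lem:calm} give the conclusions for $Z(a)$ and $Z(b)$. Transfer them to $g(a)$ and $g(b)$ by (C1) and (W3).
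\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bgi}]
Let $P_t$ be a Bers pants decomposition at $g(t)$. A bound on $i(\alpha,P_t)$ leaves finitely many pairs $(\alpha,P_t)$ up to the mapping class group, so it bounds $u_{\ep_0}(g(t))$. For any $U$, the set where $u_{\ep_0}\le U$ is an interval, and is a union of boundedly many intervals to which Lemma \ref{lem:near} applies. It remains to treat an interval $[a,b]$ on which $i(\alpha,P_t)$ exceeds a large constant.

Fix $t\in[a,b]$ and a lift $A$ of $\alpha$. Each lift of $P_t$ that crosses $A$ meets a next lift of $\alpha$ on either side, and so determines a strip $A_1,A_2$. These lifts vary monotonically along $A$. The arcs of $P_t\setminus\alpha$ fall into boundedly many parallel classes, so boundedly many strips occur in one period of $A$. Hence some $\beta\in P_t$ crosses some strip at least $c\,i(\alpha,P_t)$ times. Fix $R$ as in Proposition \ref{prop:strip}. By \eqref{eq:strip}, $\lambda>1/R$ on the $R$--ball about $g(t)$. So the overlap is not empty at one of the points $X\in\{g(a),g(b)\}$.

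We claim that $d_Y(X,\beta)\le C$. Suppose $Y$ is non-annular. The arc of $\beta$ from $A$ to the $A_i$ on the side of $Y$ is homotopic to an orthogeodesic of length at most $1$. This crosses a Bers decomposition of $X$ boundedly many times, and its initial segment is an arc of $\beta\cap Y$. Now suppose $Y$ is the annulus. The orthogonal projections of $A_1$ and $A_2$ to $A$ have length at most $\ell_\alpha$ and lie within $1$ of each other. So the projection of the lift of $\beta$ has length at most $2\ell_\alpha+1$. This proves the claim.

Thus each $\pi_Y(g(t))$ is close to $\pi_Y(g(a))$ or to $\pi_Y(g(b))$. Since $\pi_Y\circ g$ has bounded jumps, these two sets are close to each other.
\end{proof}

\begin{cor}\label{cor:nb}
For non-annular $Y\subseteq S$, the set $\pi_Y(\overline{pq})$ lies within distance $C$ of a geodesic from $\pi_Y(p)$ to $\pi_Y(q)$.
\end{cor}

\begin{proof}
We use induction on the complexity of $S$. Let $Y\ne S$. By Theorem \ref{thm:bgi}, $\pi_Y$ is coarsely constant before and after the interval on which all of $\bd Y$ is short. On that interval, $\overline{pq}$ stays within bounded distance of a geodesic in the closed stratum of $\bd Y$. Apply the inductive hypothesis to its $\Teich(Y)$--component.

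Now let $G$ be a geodesic from $\pi_S(p)$ to $\pi_S(q)$. Consider a maximal subsegment whose shadow stays at distance more than $10$ from $G$. Let $W\subsetneq S$ be non-annular. If $\bd W$ is within distance $3$ of $G$, it is never short on the subsegment. Otherwise $d_W(p,q)$ is bounded by (C2). In both cases $\pi_W$ has bounded diameter on the subsegment, by Theorem \ref{thm:bgi} or by the previous paragraph. By (C1) its shadow is then a uniform quasi-geodesic with endpoints near $G$. So it stays near $G$.
\end{proof}

\section{The length formula}\label{sec:length}

For a finite measure $\nu\ge0$ on $I$, let $w[\nu]$ be the positive solution of $w''=w^3\nu$ that equals $1$ on $\bd I$. It is the minimizer of $\int w'^2+\frac12\int w^4d\nu$. By the maximum principle, if $y\ge0$ satisfies $y''\ge y^3\nu$ and $y\le1$ on $\bd I$, then $y\le w[\nu]$. The same holds with these three inequalities reversed. By scaling $y$, changing $\nu$ or the boundary values by a bounded factor changes the solution by a bounded factor.

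\begin{lem}\label{lem:perturb}
Suppose $\nu_1\le\nu_2+h''$, where $h''$ is a finite measure and $|h|\le B$. Then $w[\nu_1]\ge c_B\,w[\nu_2]$.
\end{lem}

\begin{proof}
Let $W\le w[\nu_1]$ solve $W''=W^3\nu_1$ with a small boundary value depending on $B$. Put
\[y=W-2e^{2B}W^3-e^{B+h}W^3,\]
so that $W/2\le y\le W$. We have $(W^3)''\ge6WW'^2$ and $W^3h'^2+6W^2W'h'\ge-9WW'^2$. Therefore
\[y''\le W^3\nu_1-12e^{2B}WW'^2+e^{B+h}\big(W^3(\nu_2-\nu_1)+9WW'^2\big)\le8e^{2B}y^3\nu_2 .\]
So a bounded multiple of $y$ dominates $w[\nu_2]$.
\end{proof}

\begin{prop}\label{prop:length}
In the setting of Theorem \ref{thm:length},
\[1/\min\ell_\alpha\ \asymp\ d_\alpha(p,q)+1/\min w[F\,dt]^2 .\]
\end{prop}

\begin{proof}
By Theorem \ref{thm:bgi} we may replace $p$ and $q$ by the endpoints of $g(I)$. Let $\varrho=\min r=r(t_0)$. Corollary \ref{cor:twist} gives $d_\alpha\le C/\varrho^2$. The inequality $(r+r^7)''\ge cr^3F$ gives $r\le Cw[F\,dt]$. This proves one direction.

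For the other, fix large constants $K$ and then $\Lambda$. We may assume $K\varrho\le\sqrt{\ep_0}$. Put
\[I'=\{r\le K\varrho\},\qquad B=\int_{I'}r^3F\,dt,\qquad k=|\sigma(t_0)|=|\zeta(t_0)| .\]

\emph{Case 1: $k\ge\Lambda B$.} By \eqref{eq:collar}, on $I'$ the quantities $|\zeta|$ and $|r^3\sigma|$ are within $1\%$ of $k$ and $\varrho^3k$. In particular $\sigma$ has constant sign. Where $r\ge2\varrho$ we get $|r'|\ge k/2$, and where $r\le2\varrho$ we get $r''\ge ck^2/\varrho$. Hence $|I'|\le CK\varrho/k$. Since $|r'|\le2k$, the interval where $r\le2\varrho$ has length at least $\varrho/k$. Therefore
\[\Big|\int_{I'}J\ell^{-2}\,dt\Big|=\int_{I'}\frac{2|\sigma|}{r^3}\,dt\ge\frac c{\varrho^2},\]
with $c$ independent of $K$.

Next, $|I'|\int_{I'}F\le CK/(\Lambda\varrho^2)$. So $I'$ is a union of at most $1+CK/(\Lambda\varrho^2)$ calm intervals. Outside $I'$ the twisting is at most $C/(K\varrho)^2$, by Corollary \ref{cor:twist}. For suitable $K$ and $\Lambda$, Lemma \ref{lem:calm} now gives $d_\alpha\ge c/(2\varrho^2)-C$.

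\emph{Case 2: $k\le\Lambda B$.} For $t\notin I'$, the last estimate in \eqref{eq:collar} gives
\[|r'(t)|\le(\Lambda+C)B+C\int r^3F,\]
where the integral is over the interval between $I'$ and $t$. Let $t_1$ be a median of the measure $r^3F\,dt$ on $I'$. Define $y$ by
\[y''=2(\Lambda+C)r^3F,\qquad y(t_1)=K\varrho,\qquad y'(t_1)=0.\]
Then $y\ge r$ on $I'$ and $|y'|\ge|r'|$ outside $I'$. So $y\ge r$ everywhere. It follows that $y''\le2(\Lambda+C)y^3F$ and that $y\ge\sqrt{\ep_0}$ on $\bd I$. Hence $K\varrho=\min y\ge c\min w[F\,dt]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
An orthogeodesic $\kappa$ from $\alpha$ to $\alpha$ determines a closed curve $\gamma_\kappa$, a product of two conjugates of $\alpha^{\pm1}$, with
\[\cosh(\ell_{\gamma_\kappa}/2)=\cosh^2(\ell/2)+\sinh^2(\ell/2)\cosh|\kappa| .\]
Whenever $\ell_{\gamma_\kappa}$ is bounded, $\gamma_\kappa$ lies within bounded distance of the collar boundary from which $\kappa$ leaves. Suppose this holds for arcs $\kappa^\pm$ that leave on the two sides. Then \eqref{eq:hess} and Lemma \ref{lem:harnack} give
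\begin{equation}\label{eq:Fgamma}
F\asymp\ell''_{\gamma_{\kappa^+}}+\ell''_{\gamma_{\kappa^-}} .
\end{equation}

Let $h(t)=\ell_{\gamma_{\kappa^+}}+\ell_{\gamma_{\kappa^-}}$, where $\kappa^\pm$ are the shortest arcs at time $t$. This function is bounded and piecewise analytic. For these arcs $\bd\ell_{\gamma_\kappa}/\bd|\kappa|\asymp1$. Hence $h''=F_1\,dt-\nu_1$, where $F_1\asymp F$ and $\nu_1\asymp\nu:=\sum\eta_j\delta_{t_j}$. Lemma \ref{lem:perturb}, applied to $h$ and to $-h$, gives $w[F\,dt]\asymp w[\nu]=w$. The formula now follows from Proposition \ref{prop:length}.

For the last statement let $G(s,t)\le\dist(t,\bd I)$ be the Green's function of $I$. At the midpoint $s$ we have $G(s,t)=\frac12\dist(t,\bd I)$. Since $\int Gw^3d\nu\le1$, a lower bound on $w$ bounds $\int\dist(t,\bd I)\,d\nu$. Conversely, if this integral is bounded, apply Lemma \ref{lem:perturb} with $\nu_2=0$ and $h=-\int G\,d\nu$.
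\end{proof}

\section{Schedules}\label{sec:schedule}

In this section constants may depend on $\psi_i$, $a_i$ and $x$, but not on $n$ or $\alpha$. The geodesic $g=g_n$ has unit speed and length $|g|$.

\subsection{The scheduling problem}\label{ss:program}
The energy is strictly convex in the durations $e_i-s_i$. In an optimal schedule each interval starts at $0$ or at the end of a predecessor, since otherwise it could be lengthened. So the optimum is unique.

Put $v_i=a_i/(e_i-s_i)$. By Lagrange multipliers, a schedule is optimal exactly when there are numbers $\lambda_{ij}\ge0$, indexed by the pairs $i\prec j$ with $e_i=s_j$, such that
\begin{equation}\label{eq:flow}
\sum_j\lambda_{ij}=v_i^2\quad\text{if }e_i<1,\qquad\sum_i\lambda_{ij}=v_j^2\quad\text{if }s_j>0 .
\end{equation}
For each such pair $X_i$ and $X_j$ overlap. The weights are \emph{generic} if the $\lambda_{ij}$ can be chosen so that, at each transition, the pairs with $\lambda_{ij}>0$ form a connected graph.

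Suppose these graphs have $l$ components in all. Then the $v_i^2$ satisfy $l$ independent linear equations, one for each component. If two components occur at the same time, the transition times have at most $l-1$ degrees of freedom. Since $a_i=v_i(e_i-s_i)$, the non-generic weights lie in a semialgebraic set of dimension at most $m-1$.

By convexity and \eqref{eq:flow}, any schedule $(s',e')$ has energy at least
\begin{equation}\label{eq:slack}
E_0+\sum\lambda_{ij}(s'_j-e'_i)+\sum_{s_i=0}v_i^2s'_i+\sum_{e_i=1}v_i^2(1-e'_i).
\end{equation}

\subsection{The geodesic follows the schedule}
Call an integer vector $\mathbf j$ with $0\le j_i\le k_i$ \emph{admissible} if $j_l=k_l$ whenever $l\prec i$ and $j_i>0$. Put $x_{\mathbf j}=\psi_1^{j_1}\cdots\psi_m^{j_m}x$. Maps with unrelated indices commute. So an admissible change of the single coordinate $j_i$ moves $x_{\mathbf j}$ by a mapping class supported in $Y_i$.

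Suppose $\mathbf j$ and $\mathbf j'$ are admissible and differ only in pairwise unrelated coordinates. Comparing with a product of axes in a stratum gives
\begin{equation}\label{eq:product}
d(x_{\mathbf j},x_{\mathbf j'})=\Big(\sum L_i^2(j_i-j'_i)^2\Big)^{1/2}+O(1).
\end{equation}

For large $n$ the $Y_i$ are distinct \cite[Theorem 5.2]{CLM}. By (C4) and the triangle inequality, $\pi_{Y_i}(x_{\mathbf j})$ coarsely depends only on $j_i$ and traces a quasi-geodesic. The coefficients $d_Y(x,x_{\mathbf j})$ are $O(n)$ for annuli about curves of the $\bd Y_i$, and are bounded for all remaining $Y$.

\begin{lem}\label{lem:timing}
We have $|g|=n\sqrt{E_0}+O(1)$. There are times $t_T=(T+o(1))|g|$, for $T=0,1$ and for each transition $T$, and there are intervals $J_i$, such that:
\begin{enumerate}
\item[(a)] the endpoints of $J_i$ are within $O(1)$ of $t_{s_i}$ and $t_{e_i}$;
\item[(b)] $\bd Y_i$ is short on $J_i$, and $d_{Y_i}(g(t),g(t'))\ge c|t-t'|-C$ for $t,t'\in J_i$;
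\item[(c)] $g(t)$ is within $O(1)$ of a point $x_{\mathbf j(t)}$, where $j_i(t)=0$ for $t\le t_{s_i}$ and $j_i(t)=k_i$ for $t\ge t_{e_i}$.
\end{enumerate}
\end{lem}

\begin{proof}
Moving each $j_i$ linearly according to the optimal schedule, and using \eqref{eq:product} between transitions, gives $|g|\le n\sqrt{E_0}+O(1)$.

Fix a large $K$. Let $J_i$ run from the last time that $d_{Y_i}(x,g(t))\le K$ to the first time that $d_{Y_i}(g(t),q_n)\le K$. By Corollary \ref{cor:nb} these times occur in this order, and $\pi_{Y_i}$ is coarsely constant before and after $J_i$. By Theorem \ref{thm:bgi}, $\bd Y_i$ is short on $J_i$.

Suppose $j$ is an immediate successor of $i$. Then $Y_i$ and $Y_j$ overlap, and both boundaries have bounded length at some $x_{\mathbf j}$ with $j_i=k_i$ and $j_j=0$. So (C3) shows that $J_i$ precedes $J_j$. Thus the intervals $J_i/|g|$ form a schedule; call its energy $E'$.

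By Corollary \ref{cor:nb} and (C1), $g(t)$ is within $O(1)$ of an admissible point $x_{\mathbf j(t)}$, where $j_i(t)$ is $0$ before $J_i$ and $k_i$ after $J_i$. Cut $g$ at the endpoints of the $J_i$. On a piece of length $l$, let $b_i$ be $L_i$ times the absolute change of $j_i$. By \eqref{eq:product}, after decreasing each $b_i$ by $O(1)$ we have $\sum_ib_i^2\le l^2$. The Cauchy--Schwarz inequality gives
\[\sum_i\frac{(na_i-O(1))^2}{|J_i|}\le\sum_{\text{pieces}}\ \sum_i\frac{b_i^2}l\le|g| .\]
Hence $|g|=n\sqrt{E_0}+O(1)$ and $E'\le E_0+O(1/n)$.

So the schedule $J_i/|g|$ converges to the optimal one. By \eqref{eq:slack}, the gap between $J_i$ and $J_j$ is $O(1)$ whenever $\lambda_{ij}>0$, and the corresponding gaps at the ends of $g$ are also $O(1)$. Genericity now gives (a) and (c).

Finally, on $J_i$ the geodesic is within $O(1)$ of a geodesic in the closed stratum of $\bd Y_i$. The $\Teich(Y_i)$--component of the latter joins points near the translated axis of $\psi_i$, at distance $na_i+O(1)$, in time $O(n)$. This gives (b).
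\end{proof}

A \emph{cell} is an interval between two of the times $t_T$, and $Y_i$ is \emph{active} in it if $(t_{s_i},t_{e_i})$ meets it. Part (c) has the following consequence.
\begin{enumerate}
\item[($*$)] Suppose a closed curve $\gamma$ can be realized disjointly from all the $Y_i$ active in a cell, and has length at most $L$ at a point within $O(1)$ of $g$ in that cell. Then $g$ stays within $O(1)$ of the convex set $\{\ell_\gamma\le L\}$ throughout the cell.
\end{enumerate}
Indeed, the points $x_{\mathbf j(t)}$ in the cell differ by mapping classes that fix $\gamma$.

\begin{lem}\label{lem:kick}
Let $T$ be a transition and $\alpha\subset\bd Z_T$. Then $\alpha$ is short on $[t_T-cn,t_T+cn]$. Moreover there is a constant $K$ such that $\int_{t_T-K}^{t_T+K}F\,dt\ge c$.
\end{lem}

\begin{proof}
The mapping class carrying $x$ to $x_{\mathbf j(t_T)}$ takes $X_i$ to $Y_i$ for every $i$ that ends or starts at $T$. So $\alpha$ has bounded length at $x_{\mathbf j(t_T)}$. It cuts no $Y_i$ that is active in the two cells adjacent to $t_T$. By ($*$), the convex function $u=u_{\ep_0/4}$ is bounded on their union. Therefore $|u'|\le C/n$ within distance $cn$ of $t_T$.

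Let $Q$ be any pair of pants adjacent to $\alpha$ on a side where $Z_T$ lies. Then $\bd Q$ cuts one of the $Y_i$ that fill $Z_T$. By Lemma \ref{lem:timing}(b), the coefficient of this $Y_i$ across the window $[t_T-K,t_T+K]$ is at least $cK-C$.

For large $K$ and then large $n$, Lemma \ref{lem:near} shows that $\ell_\alpha<\ep_0/4$ somewhere in the window. The bound on $u'$ and (W1) then give the first claim, after decreasing $c$. By Lemma \ref{lem:calm} the window is not calm, so $2K\int F\ge\eta_0$ on it.
\end{proof}

\subsection{Proof of Theorem \ref{thm:schedule}}
We apply Proposition \ref{prop:length}, writing $w=w[F\,dt]$. Recall that $F\le C$ and $|I|\le Cn$.

\smallskip\emph{Direct shortening.}
Let $\alpha\subset\bd Y_i$. Since $w''\le Cw^3$, it takes time at least $c/\min w$ for $w$ to double from its minimum. So $\min w\ge c/n$.

On $J_i$, no window of a certain fixed length is calm, by Lemmas \ref{lem:calm} and \ref{lem:timing}(b). So each such window carries a definite amount of $F\,dt$. Hence, on $J_i$, the convex function $w$ passes between the values $y$ and $2y$ in time at most $C/y$. Summing over dyadic $y$ gives $cn\le|J_i|\le C/\min w$. Since $d_\alpha(x,q_n)=O(n)$, part (1) follows.

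\smallskip\emph{Other curves.}
Suppose $\alpha$ lies in no $\bd Y_i$, so that $d_\alpha(x,q_n)$ is bounded. If $I$ is empty then $N=0$ by Lemma \ref{lem:kick}, and there is nothing to prove. Otherwise let $t^1<\dots<t^N$ be the times $t_T$ with $\alpha\subset\bd Z_T$. If $N\ge1$, Lemma \ref{lem:kick} shows that they divide $I$ into intervals of length $\asymp n$. We claim that each of the $N+1$ pieces $P$ satisfies
\begin{equation}\label{eq:quiet}
\int_P\dist(t,\bd P)\,F\,dt\le C .
\end{equation}

Let $P'$ be $P$ with a large bounded neighborhood of its ends removed. Since $F\le C$, it suffices to prove \eqref{eq:quiet} for $P'$. If $\alpha$ cuts $Y_i$, then $I\cap J_i$ has bounded length by Lemma \ref{lem:timing}(b). So $\alpha$ cuts no $Y_i$ for which $J_i$ comes near $P'$.

We show that, for a small fixed $\theta$, on every interval $P''\subset P'$ of length at most $\theta n$ there are arcs $\kappa^\pm$ for which the curves $\gamma_{\kappa^\pm}$ have bounded length. Here ``near'' refers to the bounded errors in Lemma \ref{lem:timing}(a).

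Suppose first that $P''$ meets or comes near a transition time $t_T$. Take the shortest arcs at time $t_T$. At that time $\bd Z_T$ is short by Lemma \ref{lem:kick}, and so are the boundaries of the $Y_i$ that continue through $T$. The curve $\alpha$ lies outside all these subsurfaces and is not one of their boundary curves. So $\gamma_{\kappa^\pm}$ avoid them, and ($*$) applies on the two cells adjacent to $t_T$.

Otherwise $P''$ lies inside a single cell between consecutive times $t_T$. Take the shortest arcs at the endpoint of $P''$ closer to the boundary of this cell. For the same reason, ($*$) applies on this cell.

In both cases the distance from $g(t)$ to $\{\ell_{\gamma_{\kappa^\pm}}\le L\}$, for a fixed $L$, is convex and vanishes at the chosen time. It is bounded for a time at least $cn$ in the relevant directions. So it is $O(\theta)$ on $P''$, and the lengths are bounded on $P''$ by (W2).

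By \eqref{eq:Fgamma}, $F$ is dominated on $P''$ by the second derivative of a bounded convex function. Thus $\int_{P''}\dist(t,\bd P'')F\,dt\le C$. Covering $P'$ by boundedly many such intervals, overlapping by half, proves \eqref{eq:quiet}.

Let $\nu=\sum_{k=1}^N\delta_{t^k}$. On each piece $P$, solve $h''=F$ with $h=0$ on $\bd P$. By \eqref{eq:quiet} and $F\le C$, both $h$ and $h'$ are bounded. So $F\,dt\le C\nu+h''$. On the other hand, Lemma \ref{lem:kick} lets us move a definite amount of $F\,dt$ a bounded distance to each $t^k$. So $c\nu\le F\,dt+h_1''$ with $h_1$ bounded. Lemma \ref{lem:perturb} gives $w\asymp w[\nu]$. For $N=0$ this finishes the proof.

For $N\ge1$, put $\varepsilon_j=(1-3^{-j})/2$, so that $\varepsilon_0=0$ and $3\varepsilon_j=1+\varepsilon_{j-1}$. Let $y$ be piecewise linear, equal to $1$ on $\bd I$, with
\[y(t^k)=n^{-\varepsilon_j},\qquad j=\min\{k,N+1-k\}.\]
For large $n$ the slope of $y$ increases at $t^k$ by an amount comparable to $n^{-1-\varepsilon_{j-1}}=y(t^k)^3$. Hence $w[\nu]\asymp y$. The minimum of $y^2$ is $n^{-2\varepsilon_{\lceil N/2\rceil}}$, which proves (2). \qed

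\smallskip
Every value of $N$ occurs. Take $N+1$ subsurfaces of a subsurface $Z\subsetneq S$, any two of which overlap and fill $Z$, and none of which shares a boundary curve with $Z$. The order $\prec$ is then total, all weights are generic, and $Z_T=Z$ at each of the $N$ transitions.

\section{Equal coefficients and different itineraries}\label{sec:nogo}

\begin{proof}[Proof of Theorem \ref{thm:nogo}]
Place the $14$ punctures in order on a line. For $1\le i\le6$, let $X_i$ be a round disk containing the punctures $2i-1,\dots,2i+2$. Then $X_i$ and $X_j$ overlap if $|i-j|=1$, and are disjoint if $|i-j|>1$. The subsurfaces $X_3$ and $X_4$ fill the disk $Z$ containing the punctures $5,\dots,10$. Let $\alpha=\bd Z$.

Choose partial pseudo-Anosov maps $\psi_i$ supported on $X_i$. After passing to a power and composing with a boundary twist, we may assume that $\psi_i$ has fractional Dehn twist coefficient zero. Then $d_{\bd X_i}(x,\psi_i^kx)$ is bounded in $k$.

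Consider the word in which the letters occur in the order $2,4,6,1,3,5$. After a translation its endpoints are
\[\psi_2^{-k_2}\psi_4^{-k_4}\psi_6^{-k_6}x\qquad\text{and}\qquad\psi_1^{k_1}\psi_3^{k_3}\psi_5^{k_5}x,\]
and $Y_i=X_i$ for all $i$. The order relations are
\[2\prec1,\quad2\prec3,\quad4\prec3,\quad4\prec5,\quad6\prec5 .\]
Take the weights $(a_1,\dots,a_6)=(A,1,1,1,1,A)$.

If $A<1$, let the even intervals be $[0,\frac12]$ and the odd ones $[\frac12,1]$. Equations \eqref{eq:flow} hold with the positive multipliers
\[4A^2,\quad4(1-A^2),\quad4A^2,\quad4(1-A^2),\quad4A^2\]
on the five relations. So this schedule is optimal and the weights are generic. There is one transition, and $Z_{1/2}=S$. By Theorem \ref{thm:schedule}, $\ell_\alpha$ is bounded below.

If $A>1$, let $2$ hand over to $1$ at time $\frac1{1+A}$, let $4$ hand over to $3$ at time $\frac12$, and let $6$ hand over to $5$ at time $\frac A{1+A}$. This is a schedule, and the two speeds at each transition are equal. So it is optimal and the weights are generic. Now $Z_{1/2}=Z$, and $\alpha$ bounds neither of the other two subsurfaces $Z_T$. By Theorem \ref{thm:schedule}, $\min\ell_\alpha\asymp n^{-2/3}$.

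It remains to give the two families the same coefficients. Let $\tau_i$ be the stable translation length of $\psi_i$ on $\CC(X_i)$. The coefficient of $X_i$ is $na_i\tau_i/L_i+O(1)$, and all other coefficients are bounded.

The ratio $L/\tau$ is not constant on the pseudo-Anosov maps of the five-holed sphere. Indeed, let $\chi$ and $\chi'$ be partial pseudo-Anosov maps whose supports overlap and fill it. Then $\chi^k\chi'^k$ is pseudo-Anosov for large $k$ \cite{CLM}. Its translation length on the curve complex is bounded, while its WP translation length tends to infinity by (C1).

So we can choose maps with ratios $\varrho<\varrho'$, and numbers $A<1<A'$ with $A/\varrho=A'/\varrho'$. In the first family use the weight $A$ and the ratio $\varrho$ for $\psi_1$ and $\psi_6$. In the second use $A'$ and $\varrho'$. Use the same $\psi_2,\dots,\psi_5$ in both. The coefficients of the two families then agree up to a bounded error, and those of $X_3$ and $X_4$ tend to infinity.
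\end{proof}

\begin{thebibliography}{BMM2}

\bibitem[AOS]{AOS} F. Ardila, M. Owen and S. Sullivant, \emph{Geodesics in CAT(0) cubical complexes}, Adv. in Appl. Math. 48 (2012).

\bibitem[Be]{Be} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem[Br]{Br} J. Brock, \emph{The Weil--Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003).

\bibitem[BMM1]{BMM1} J. Brock, H. Masur and Y. Minsky, \emph{Asymptotics of Weil--Petersson geodesics I}, Geom. Funct. Anal. 19 (2010).

\bibitem[BMM2]{BMM2} J. Brock, H. Masur and Y. Minsky, \emph{Asymptotics of Weil--Petersson geodesics II}, Geom. Funct. Anal. 21 (2011).

\bibitem[CLM]{CLM} M. Clay, C. Leininger and J. Mangahas, \emph{The geometry of right-angled Artin subgroups of mapping class groups}, Groups Geom. Dyn. 6 (2012).

\bibitem[DW]{DW} G. Daskalopoulos and R. Wentworth, \emph{Classification of Weil--Petersson isometries}, Amer. J. Math. 125 (2003).

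\bibitem[MM1]{MM1} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I}, Invent. Math. 138 (1999).

\bibitem[MM2]{MM2} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II}, Geom. Funct. Anal. 10 (2000).

\bibitem[Mi]{Mi} Y. Minsky, \emph{The classification of Kleinian surface groups, I: models and bounds}, Ann. of Math. 171 (2010).

\bibitem[MMo]{MMo} Y. Minsky and B. Modami, \emph{Bottlenecks for Weil--Petersson geodesics}, arXiv:2001.11476.

\bibitem[Mo]{Mo} B. Modami, \emph{Prescribing the behavior of Weil--Petersson geodesics in the moduli space of Riemann surfaces}, J. Topol. Anal. 7 (2015).

\bibitem[OP]{OP} M. Owen and J. S. Provan, \emph{A fast algorithm for computing geodesic distances in tree space}, IEEE/ACM Trans. Comput. Biol. Bioinform. 8 (2011).

\bibitem[R]{R} K. Rafi, \emph{A characterization of short curves of a Teichm\"uller geodesic}, Geom. Topol. 9 (2005).

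\bibitem[RT]{RT} M. Rupflin and P. Topping, \emph{Horizontal curves of hyperbolic metrics}, arXiv:1605.06691.

\bibitem[T]{T} A. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.

\bibitem[Wf]{Wf} M. Wolf, \emph{The Weil--Petersson Hessian of length on Teichm\"uller space}, J. Differential Geom. 91 (2012).

\bibitem[Wo]{Wo} S. Wolpert, \emph{Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. 79 (2008).

\bibitem[Y]{Y} S. Yamada, \emph{Local and global aspects of Weil--Petersson geometry}, arXiv:1206.2083.

\end{thebibliography}

\end{document}
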